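\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title[Axisymmetric Euler flows beyond blow-up]{The 3D axisymmetric Euler equations without swirl beyond blow-up: the sharp threshold for uniqueness under the local energy inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how classical axisymmetric Euler flows without swirl continue after they blow up. For every $\alpha<1/3$ we construct a $C^{1,\alpha}$ datum of finite energy whose classical solution has infinitely many global continuations that are locally bounded, axisymmetric, free of swirl and satisfy the local energy inequality. They begin to lose energy at the blow-up time. The range of $\alpha$ is optimal. We also construct an energy-conserving continuation with $\omega_\theta/r\in L^1\cap L^{5/2}$ whose singularity lasts for an interval of time and leaves the axis of symmetry.
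\end{abstract}

\maketitle

\section{Introduction and main results}

We consider the Cauchy problem for the incompressible Euler equations in $\R^3$,
\begin{equation}\label{euler}
\p_tu+u\cdot\nabla u+\nabla p=0,\qquad \dv u=0,\qquad u|_{t=0}=u_0,
\end{equation}
where $u$ is the velocity and $p$ the pressure. We write $\omega=\nabla\times u$.

In two dimensions, bounded vorticity gives a unique global solution \cite{Y}. Weak solutions exist for vorticity in $L^1\cap L^p$ \cite{DM} and for vortex sheets of one sign \cite{D1}. A classical solution never leaves the uniqueness class, and the recent examples of non-uniqueness \cite{Choi,Coi,HQSZ} start from unbounded vorticity.

For three-dimensional axisymmetric flows without swirl, the transport of $\omega_\theta/r$ again leads to a weak and a classical theory. After the works \cite{CK,CI,JWY}, Jiu, Liu and Niu \cite{JLN} obtained global weak solutions whenever $\omega_\theta/r\in L^1\cap L^p$ initially, for some $p>1$. Data in $C^{1,\alpha}\cap L^2$ with compactly supported vorticity give global classical solutions if $\alpha\ge1/3$ \cite{UY,Dan,SWZ}. Below this exponent blow-up occurs. It was proved for small $\alpha$ in \cite{E,EGM,CMZ}, and for all $\alpha<1/3$ in \cite{Shk,Chen,SWZZ,BC}. For smooth data without this symmetry, see \cite{ABC}.

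The two theories overlap. A compactly supported $C^\alpha$ vorticity satisfies the hypothesis of \cite{JLN}, so each of these singular solutions can be continued for all time. The continuation can be chosen to conserve energy; see \cite{BCK} and the announcement in \cite{BC}. However, it comes from a compactness argument, which neither shows that it is unique nor describes it.

The question of uniqueness is meaningful only under an energy condition. Such a condition forces a weak solution to agree with the classical one while the latter exists \cite{L,BDS}. De Lellis and Sz\'ekelyhidi \cite{DS1} showed that it does not give uniqueness in general. Further examples appear in \cite{M,CZZ}, in \cite{BW} for axisymmetric flows without swirl, and in \cite{I,DK,GK} under the local energy inequality. In these works the solutions branch from a datum which is not classical. We therefore ask: if the datum is classical, do the symmetry and the local energy inequality together select one continuation?

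We show that they do not, for any $\alpha<1/3$. There are two difficulties.

The first is to control a solution after its blow-up time. Suppose that vorticity of size $\gamma|x|^{-\gamma}$, with $\gamma$ small, occupies the sector $z\approx r$ at all small scales and is odd in $z$. About $1/\gamma$ dyadic shells then add up to the hyperbolic flow $|x|^{-\gamma}(re_r-2ze_z)$, while the error is that of a single shell. Each particle crosses the sector only once. Hence we may \emph{prescribe} the vorticity there, both before and after the blow-up, and define the datum by carrying it back along the flow. A particle that crosses at distance $\lambda$ starts at $r\approx\lambda^{3/2}$ with vorticity about $\lambda^{1/2}\approx r^{1/3}$, which explains the exponent. The expansion of the velocity follows the idea of Kiselev--\v Sver\'ak \cite{KS} and Elgindi \cite{E}. For self-similar profiles before blow-up, a fixed point argument with vorticity prescribed on a transversal curve was used in \cite{SWZZ}.

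The second difficulty is to create oscillations without supplying energy. We use the Reynolds stress $\mu(e_r\otimes e_r+e_z\otimes e_z)$, which has the form of Delort's defect measure \cite{D2}. It receives energy from the mean flow at the rate $\mu u_r/r$. In our flow $u_r/r$ is so large near the origin that $\mu$ can grow from zero at the blow-up time. We then remove the stress, together with an energy current as in \cite{I,DK}, by an iteration of the type introduced in \cite{N,DS2}.

\begin{definition}\label{def}
A \emph{weak solution} of \eqref{euler} is a weakly continuous map $v:[0,\infty)\to L^2(\R^3)$ with $v(0)=u_0$ which solves the equations in distributions. It is \emph{admissible} if $\|v(t)\|_{L^2}\le\|u_0\|_{L^2}$ for all $t$. It is \emph{locally dissipative} if in addition $v\in L^3_{\rm loc}$, $p\in L^{3/2}_{\rm loc}$ and
\[
\mathcal D[v]:=-\p_t\frac{|v|^2}2-\dv\Big[\Big(\frac{|v|^2}2+p\Big)v\Big]\ge0 .
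\]
\end{definition}

Let $\mathcal X^\alpha$ denote the set of divergence-free axisymmetric fields without swirl in $C^{1,\alpha}\cap L^2(\R^3)$ whose vorticity has compact support.

\begin{theorem}\label{main}
Let $0<\alpha<1/3$. There exist $u_0\in\mathcal X^\alpha$, $T>0$ and a continuous function $E$, constant on $[0,T]$ and on $[2T,\infty)$ and strictly decreasing on $[T,2T]$, with the following properties.
\begin{enumerate}
\item[(i)] The classical solution with datum $u_0$ blows up at time $T$.
\item[(ii)] There are infinitely many locally dissipative solutions $v\in C([0,\infty);L^2)$ with datum $u_0$ and $\frac12\|v(t)\|_{L^2}^2=E(t)$ for all $t$. They are axisymmetric without swirl and bounded on bounded time intervals.
\item[(iii)] There are infinitely many admissible solutions with the same datum, energy and symmetry which are continuous on $\R^3\times[0,\infty)$.
\item[(iv)] There is also a solution with the same datum and symmetry, constant energy and $\mathcal D=0$.
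\end{enumerate}
All these solutions agree on $[0,T]$. In both {\rm(ii)} and {\rm(iii)}, infinitely many of them are distinct on every interval $(T,T+\tau)$.
\end{theorem}

Together with the known results recalled in Lemma \ref{known}, this determines the threshold.

\begin{corollary}
Let $0<\alpha<1$. Every datum in $\mathcal X^\alpha$ has exactly one locally dissipative axisymmetric solution without swirl if and only if $\alpha\ge1/3$. The same holds for admissible solutions.
\end{corollary}

Our second result describes a continuation in the class of \cite{JLN}.

\begin{theorem}\label{second}
Let $0<\alpha<1/3$. There exist $T,\gamma,c>0$, a datum in $\mathcal X^\alpha$ whose classical solution blows up at time $T$, and a continuous energy-conserving continuation $u$, axisymmetric without swirl and with $\omega_\theta/r\in L^\infty_{\rm loc}([0,\infty);L^1\cap L^{5/2})$, such that for every $t\in(T,2T]$:
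\begin{enumerate}
\item[(i)] $u_z(0,z,t)\le-cz^{1-\gamma}$ and $u_r(r,0,t)\ge cr^{1-\gamma}$ for $0<r,z\le c$;
\item[(ii)] $\omega(t)\notin L^3(\{r\ge c(t-T)^{1/\gamma}\})$.
\end{enumerate}
\end{theorem}

By (i), a segment of the axis falls into the origin in finite time, and trajectories leave the origin along the plane $z=0$. By (ii), the singularity does not stay on the axis.

\begin{remark}
The solutions in Theorem \ref{main}(ii) and (iii) are not claimed to have integrable vorticity. We do not decide whether the continuation is unique among limits of smooth axisymmetric flows without swirl.
\end{remark}

Section 2 fixes the notation and collects basic lemmas. Section 3 contains the a priori estimates for the velocity and its trajectories. In Section 4 we construct the mean flow and prove the two theorems.

\section{Preliminary}

A vector field is \emph{axisymmetric without swirl} if it has the form $u=u_r(r,z)e_r+u_z(r,z)e_z$ in cylindrical coordinates. Its vorticity can be written as
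\[
\omega=-q\,re_\theta,\qquad q=\frac{\p_ru_z-\p_zu_r}{r}.
\]
Conversely, for an axisymmetric function $q$ we set
\[
\mathcal Bq(x)=\frac1{4\pi}\int\frac{\omega(y)\times(x-y)}{|x-y|^3}\,dy,\qquad\omega=-q\,re_\theta .
\]
Unless stated otherwise, integrals and norms refer to Lebesgue measure in $\R^3$. We write $B_R=\{|x|<R\}$.

\begin{lemma}\label{known}
Let $0<\alpha<1$ and $u_0\in\mathcal X^\alpha$.
\begin{enumerate}
\item[(a)] There is a unique classical $C^{1,\alpha}\cap L^2$ solution on a maximal interval $[0,T_*)$. If $T_*<\infty$, then $\int_0^{T_*}\|\omega\|_{L^\infty}dt=\infty$ \cite{Ch}.
\item[(b)] Every admissible solution agrees with it as long as both exist \cite{L,BDS}.
\item[(c)] If $\alpha\ge1/3$, then $T_*=\infty$ \cite{Dan,SWZ}.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{BS}
For axisymmetric $q\in L^{5/2}$ supported in $\overline{B_R}$,
\[
\|\mathcal Bq\|_{L^\infty}\le CR^{4/5}\|q\|_{L^{5/2}} .
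\]
On such functions $\mathcal B$ is compact into $C_0\cap L^2$, and $\nabla\mathcal B$ is bounded into $L^2\cap L^{5/2}$.
\end{lemma}

\begin{proof}
Let $d$ be the distance from $(r_x,z_x)$ to $(r_y,z_y)$. The angular average of $|x-y|^{-2}$ equals $d^{-1}(d^2+4r_xr_y)^{-1/2}\le(dr_y)^{-1}$. Hence $|\mathcal Bq(x)|\le C\int|q|d^{-1}dy$. The norm of $d^{-1}$ in $L^{5/3}(B_R)$ is at most $CR^{4/5}$, which gives the first bound.

On the set $d<\eta$ this norm is at most $CR^{3/5}\eta^{1/5}$. Thus $\mathcal B$ is a norm limit of operators with continuous kernels. Together with the decay $O(|x|^{-2})$, this gives compactness. The last assertion is the Calder\'on--Zygmund inequality.
\end{proof}

We shall work with the forced equation
\begin{equation}\label{trans}
\p_tq+\dv(uq)=f:=r^{-2}\p_z\mu,\qquad u=\mathcal Bq .
\end{equation}
Here $\mu(x,t)$ is an axisymmetric Lipschitz function with compact support, such that $\mu/r$ is bounded and $f\in L^\infty_tL^{5/2}$.

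\begin{lemma}\label{weak}
{\rm(a)} Let $q\in L^\infty(0,t_1;L^{5/2})$ be a compactly supported axisymmetric solution of \eqref{trans}. Then $u$ is bounded and continuous, and $u\in C([0,t_1];L^2)$. There is a pressure $p\in C([0,t_1];L^2)$, continuous off the axis, such that
\begin{gather}
\p_tu+\dv\big(u\otimes u+\mu(e_r\otimes e_r+e_z\otimes e_z)\big)+\nabla p=0,\label{mom}\\
\p_t\frac{|u|^2}2+\dv\Big[\Big(\frac{|u|^2}2+p+\mu\Big)u\Big]=-\mu\frac{u_r}r .\label{en}
\end{gather}
{\rm(b)} If $\mu=0$, every compactly supported axisymmetric $q_0\in L^{5/2}$ is the datum of a global solution which satisfies the hypotheses of {\rm(a)} for every $t_1$. It conserves energy.
\end{lemma}

\begin{proof}
(a) The equation makes $q$ weakly continuous in time, so Lemma \ref{BS} gives the continuity of $u$. The field $re_\theta$ commutes with $u$. Therefore \eqref{trans} is the curl of the Euler equations with the force $-\mu e_r/r$. Since
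\[
\dv\big(\mu(e_r\otimes e_r+e_z\otimes e_z)\big)=\nabla\mu+\mu e_r/r,
\]
we obtain \eqref{mom}. Here $p$ is a Calder\'on--Zygmund operator applied to the tensor in \eqref{mom}, so $p\in C_tL^2$ and $\nabla p\in L^\infty_t(L^2\cap L^{5/2})$. Morrey's inequality in the variables $(r,z)$ and interpolation give the continuity of $p$ off the axis. All terms of \eqref{mom} lie in $L^\infty_tL^2$, so we may multiply by $u$ to get \eqref{en}.

(b) This is a simple case of \cite{JLN}. Mollify $q_0$ and take the global smooth solutions of \cite{UY}. Their $L^{5/2}$ norms are conserved, and the radii of their supports satisfy $\dot R\le CR^{4/5}$. Lemma \ref{BS} allows us to pass to the limit. Energy conservation follows from \eqref{en}.
\end{proof}

\section{A priori estimates of velocity fields}

Let $\gamma>0$ be small, and put
\[
T=\gamma,\qquad I=[0,2T],\qquad\delta=A\gamma .
\]
The absolute constant $A\ge1$ is fixed in Proposition \ref{inv}. We always assume that $\delta$ is below a suitable absolute constant. The letters $C,c$ denote positive constants independent of $A$, $\gamma$ and the parameter $\ep\in(0,1)$ below. The constants $C_\gamma,c_\gamma$ may depend on $\gamma$.

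\subsection{Estimates near the stagnation point}

Fix Lipschitz functions $\chi,\zeta$ with values in $[0,1]$. We require $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$, while $\zeta=1$ on $[\frac12,2]$ and $\zeta=0$ outside $(\frac13,3)$. Define
\begin{gather*}
\Theta(x,t)=\gamma|x|^{-1-\gamma}\,\zeta(z/r)\,\chi(2|x|^\gamma)\,\chi\big(\gamma^2(T-t)|x|^{-\gamma}\big),\\
\chi_\ep(x)=1-\chi(|x|/\ep),\qquad\Theta_\ep=\chi_\ep\Theta .
\end{gather*}
The last factor in $\Theta$ switches on smaller and smaller scales as $t\uparrow T$. We have $|\nabla\Theta_\ep|\le C|x|^{-2-\gamma}$.

Let $\mathcal K_\ep$ be the set of continuous axisymmetric functions $q$ on $\R^3\times I$ which are odd in $z$, vanish for $|x|\ge2$, and satisfy at all times
\begin{align}
&\tfrac12\Theta_\ep\le q\le2\ep^{-2}&&\text{for }z>0,\label{K1}\\
&q\le\delta|x|^{-1-\gamma}(|x|/r)^{3/4}&&\text{for }z\ge r/8,\label{K2}\\
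&\|q\|_{L^{5/2}(B_{2\ell}\setminus B_\ell)}\le\delta\ell^{1/5-\gamma}&&\text{for }\ell>0.\label{K3}
\end{align}
This set is closed, bounded and convex. For large $A$ it contains the odd extension of $\Theta_\ep$.

In the rest of this section $q\in\mathcal K_\ep$ and $u=\mathcal Bq$. Put $\Lambda={\rm diag}(1,1,-2)$ and
\[
\Sigma(x,t)=\frac3{8\pi}\int_{|y|>|x|}\frac{r_y^2z_y}{|y|^5}\,q(y,t)\,dy .
\]

\begin{lemma}\label{vel}
{\rm(i)} We have $0\le\Sigma\le CA|x|^{-\gamma}$ and $|u-\Sigma\Lambda x|\le C\delta|x|^{1-\gamma}$.

{\rm(ii)} There is an absolute $c_1\in(0,1)$ such that, if $z\ge r/4$ and $0<d=|x'-x|\le\min(r,c_1|x|)$, then
\[
|u(x')-u(x)-\Sigma(x)\Lambda(x'-x)|\le C\delta|x|^{-\gamma}d\Big(1+\Big(\frac r{|x|}\Big)^{1/4}\log\frac rd\Big).
\]
Moreover, $|u_r-\Sigma r|\le C\delta|x|^{-\gamma}r$ for all $z\ge0$.

{\rm(iii)} We have $\Sigma\ge c|x|^{-\gamma}$ on the set
\[
\mathcal A=\big\{|x|\ge\ep/8,\ \ |x|^\gamma\le1/32,\ \ \gamma^2(T-t)\le4|x|^\gamma\big\}.
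\]
\end{lemma}

\begin{proof}
Let $\ell=|x|$. By \eqref{K3}, $\int_{B_{2s}\setminus B_s}|\omega|\le C\delta s^{3-\gamma}$. This shell therefore contributes at most $C\delta s^{-\gamma}$ to $\Sigma$. Summation gives $\Sigma\le C\delta\gamma^{-1}\ell^{-\gamma}$, and $\Sigma\ge0$ by \eqref{K1}.

Write $u=u^{\rm in}+u^{\rm out}$, where the two parts are generated by $|y|<4\ell$ and $|y|>4\ell$. Lemma \ref{BS} and \eqref{K3} give $|u^{\rm in}|\le C\delta\ell^{1-\gamma}$. By symmetry $u^{\rm out}(0)=0$, and $\nabla u^{\rm out}(0)$ is a multiple of $\Lambda$. On the axis,
\[
u^{\rm out}_z(0,z)=-\frac1{4\pi}\int_{|y|>4\ell}\frac{r_y^2\,q(y)}{(r_y^2+(z-z_y)^2)^{3/2}}\,dy .
\]
Differentiation at $z=0$ shows that the multiple is $\Sigma(4x)=\Sigma(x)+O(\delta\ell^{-\gamma})$. On $B_{2\ell}$ we have
\[
|\nabla^2u^{\rm out}|\le C\int_{|y|>4\ell}|\omega||y|^{-4}dy\le C\delta\ell^{-1-\gamma}.
\]
Thus $|\nabla u^{\rm out}-\Sigma(x)\Lambda|\le C\delta\ell^{-\gamma}$ on $B_{2\ell}$, and (i) follows.

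For (ii), choose $c_1\le1/8$ so small that the ball $B=B(x,4c_1\ell)$ lies in $\{z\ge r/8\}$. The vorticity in $B_{4\ell}\setminus B$ generates a field whose gradient on $B(x,c_1\ell)$ is at most $C\delta\ell^{-\gamma}$. For $y\in B$, \eqref{K2} gives
\[
|\omega(y)|\le C\delta\ell^{-\gamma}\big((r+|y-x|)/\ell\big)^{1/4}.
\]
The region $|y-x|\le2d$ contributes at most $C\delta\ell^{-\gamma}d$ to $u(x')-u(x)$. On the rest of $B$ the two kernels differ by at most $Cd|y-x|^{-3}$, and
\[
\int_{2d}^{\ell}\Big(\frac{r+s}\ell\Big)^{1/4}\frac{ds}s\le C\Big(1+\Big(\frac r\ell\Big)^{1/4}\log\frac rd\Big).
\]
This proves the first bound in (ii). If $r\le c_1\ell$, the second follows by taking for $x'$ the projection of $x$ on the axis. Otherwise it follows from (i).

For (iii), consider the shell $4\ell^\gamma\le|y|^\gamma\le8\ell^\gamma$. There $\Theta_\ep=\gamma|y|^{-1-\gamma}\zeta(z_y/r_y)$. By \eqref{K1}, this shell contributes at least $c\gamma\int s^{-1-\gamma}ds=c\ell^{-\gamma}/8$ to $\Sigma$.
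\end{proof}

\subsection{Estimates along trajectories}

Since $\omega$ is bounded, $u$ is log-Lipschitz. Its flow $X(t,x)$ preserves volume, the axis and the half-space $z>0$. Let $X(t)$, $t\in I$, be a trajectory with cylindrical coordinates $r(t),z(t)$. We say that it is \emph{marked at time $s$ and scale $\lambda$} if $\Theta_\ep(X(s),s)>0$ and $|X(s)|=\lambda$.

\begin{lemma}\label{traj}
For such a trajectory, every $t\in I$ and $\ell=|X(t)|$:
\begin{enumerate}
\item[(a)] $\lambda/4\le\ell<2$ and $|t-s|\le C\ell^\gamma\log(8\ell/\lambda)$;
\item[(b)] if $z(t)\ge r(t)/8$, then $r(t)/\ell\le C(\lambda/\ell)^{3/2-C\delta}$;
\item[(c)] if $t\le s$, then $z(t)\ge r(t)/4$ and $\gamma^2(T-t)\le4\ell^\gamma$.
\end{enumerate}
Furthermore,
\begin{equation}\label{ints}
\begin{gathered}
\int_0^s|X|^{-\gamma}dt\le C\log\frac2\lambda,\\
\int_0^s|X|^{-\gamma}\Big(\frac r{|X|}\Big)^{1/4}dt+\int_{\{1/3\le z/r\le3\}}|X|^{-\gamma}dt\le C .
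\end{gathered}
\end{equation}
If $\lambda^\gamma<1/64$ and $t\ge s$, then $r(t)^\gamma\ge c\gamma(t-s)$.
\end{lemma}

\begin{proof}
Marking implies $\ep<\lambda<1$, $1/3<z(s)/r(s)<3$ and $\gamma^2(T-s)<2\lambda^\gamma$. By Lemma \ref{vel}(i),
\begin{equation}\label{speed}
|u|\le CA|x|^{1-\gamma}.
\end{equation}
Hence $|X|^\gamma$ varies by at most $C\delta\le1/128$ on $I$.

If $\lambda^\gamma\ge1/64$, then $|X|^{-\gamma}\le128$ and $|X(t)-X(s)|\le C\delta\lambda$ on $I$. All the assertions follow at once.

Suppose that $\lambda^\gamma<1/64$. Then $|X|^\gamma<1/32$ on $I$, and $(X(s),s)$ lies in the interior of $\mathcal A$. As long as the trajectory stays in $\mathcal A$, Lemma \ref{vel} gives
\begin{equation}\label{ode}
\frac{\dot r}r=\Sigma\,(1+O(\delta)),\qquad\text{and}\qquad\frac{\dot z}z=-2\Sigma\,(1+O(\delta))\ \text{ if }z\ge\frac r{16}.
\end{equation}
In particular,
\begin{equation}\label{angle}
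\frac d{dt}\log\frac zr\le-2\Sigma\le-c|X|^{-\gamma}\qquad\text{if }z\ge\frac r{16}.
\end{equation}
So $z\le3r$ for $t\ge s$, and $z\ge r/3$ for $t\le s$.

Put $\varrho=r$ for $t>s$ and $\varrho=z$ for $t<s$. Then $|X|/4\le\varrho\le|X|$. The function $\varrho$ starts above $\lambda/4$ and increases with $|t-s|$, at a logarithmic rate of at least $c\varrho^{-\gamma}$. Therefore
\[
\varrho(t)^\gamma\ge(\lambda/4)^\gamma+c\gamma|t-s|,\qquad\gamma^2(T-t)\le2\lambda^\gamma+\gamma^2|t-s|\le3\varrho(t)^\gamma .
\]
It follows that the trajectory never leaves $\mathcal A$. This also proves (c) and the last assertion. Since $\varrho\le\ell$ between the times $s$ and $t$, we have $c\ell^{-\gamma}|t-s|\le\log(4\ell/\lambda)$, which gives (a).

For $t\le s$, \eqref{ode} yields $r(t)\le r(s)\,(z(s)/z(t))^{1/2-C\delta}$, which implies (b). If $t\ge s$ and $z(t)\ge r(t)/8$, then \eqref{angle} shows that $z/r\in[1/8,3]$ on $[s,t]$ and that $\int_s^t\Sigma\le C$. Thus $\ell\le C\lambda$, and (b) holds again.

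Finally, the first bound in \eqref{ints} follows from the equation for $z$ in \eqref{ode}, and the second from \eqref{angle}.
\end{proof}

\section{Non-uniqueness of weak solutions}

\subsection{Approximate solutions and the mean flow}

For $T<t<2T$ let $L(t)=(\gamma^2(t-T))^{1/\gamma}$ and
\[
\mu=\gamma^2L^{2-2\gamma}\Big[\frac{2T-t}{100T}-\Big(\frac rL-1\Big)^2-\Big(\frac{|z|}L-1\Big)^2\Big]_+^3 .
\]
Set $\mu=0$ at all other times. The set $Q=\{\mu>0\}$ consists of two solid tori which emerge from the origin at time $T$ and shrink to circles at time $2T$. On $Q$, both $r/L$ and $|z|/L$ lie in $(0.9,1.1)$.

We have $\dot L/L=\gamma L^{-\gamma}$, and $L^{2\gamma-2}\mu$ decreases in time for fixed $x/L$. Hence
\begin{equation}\label{muev}
\p_t\mu+\dv\Big(\mu\frac{\dot L}Lx\Big)\le5\gamma L^{-\gamma}\mu .
\end{equation}
The function $f=r^{-2}\p_z\mu$ is odd in $z$ and satisfies
\begin{equation}\label{fb}
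|f|\le C\gamma|x|^{-\gamma}\Theta\qquad(z>0).
\end{equation}
In particular, $\mu$ meets the conditions stated after \eqref{trans}.

Fix $\kappa\in\{0,1\}$. Given $q\in\mathcal K_\ep$ with flow $X$, define
\[
M(x)=\max_{s\in I}\Theta_\ep(X(s,x),s).
\]
Let $\mathcal Tq$ be the function, odd in $z$, given for $z>0$ by
\[
\mathcal Tq(X(t,x),t)=M(x)+\kappa\int_0^t(\chi_\ep f)(X(s,x),s)\,ds .
\]

\begin{proposition}\label{inv}
If $A$ is a large absolute constant and $\gamma$ is small, then $\mathcal T\mathcal K_\ep\subset\mathcal K_\ep$. Moreover, with $\beta=2/3+C\delta$ and uniformly in $\ep$,
\begin{gather}
M\le C_\gamma r^{-\beta},\qquad\|M\,re_\theta\|_{C^{1-\beta}(\R^3)}\le C_\gamma,\label{hol}\\
\|r\,\mathcal Tq(t)\|_{L^\infty}\le C_\gamma(T-t)^{-1-1/\gamma}\quad\text{for }t<T.\label{bdd}
\end{gather}
\end{proposition}

\begin{proof}
{\bf Step 1: invariance.} By \eqref{fb} and \eqref{ints}, the integral in the definition of $\mathcal T$ is at most $C\gamma M\le M/2$ in absolute value. So, along each trajectory in $z>0$,
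\[
M/2\le\mathcal Tq\le3M/2 .
\]
This gives \eqref{K1}. If $M>0$, the trajectory is marked at a maximizing time $s$ and some scale $\lambda$, and $M\le\gamma\lambda^{-1-\gamma}$. Lemma \ref{traj}(a) gives the support condition. Where $z\ge r/8$, Lemma \ref{traj}(b) gives
\[
\mathcal Tq\le C\gamma|x|^{-1-\gamma}(|x|/r)^{(1+\gamma)/(3/2-C\delta)} .
\]
This implies \eqref{K2} if $A\ge C$.

To prove \eqref{K3}, fix $t$ and $\ell$, and put $\lambda_k=2^{3-k}\ell$ for $k\ge0$. Let $E_k$ be the set of points of $B_{2\ell}\setminus B_\ell$ whose trajectory through them at time $t$ is marked at a scale in $(\lambda_k/2,\lambda_k]$. By Lemma \ref{traj}(a), larger scales do not occur, and the marking time satisfies $|t-s|\le C(k+1)\ell^\gamma$. By \eqref{speed}, the trajectory lies in $B_{2\lambda_k}$ at all times within $c\lambda_k^\gamma/A$ of $s$. It therefore lies in this ball at one of $CA(k+1)2^{k\gamma}$ fixed times. Since the flow preserves volume,
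\[
|E_k|\le CA(k+1)2^{k\gamma}\lambda_k^3 .
\]
Consequently,
\[
\int_{B_{2\ell}\setminus B_\ell}|\mathcal Tq|^{5/2}\le C\sum_k|E_k|\big(\gamma\lambda_k^{-1-\gamma}\big)^{5/2}\le CA\big(\gamma\ell^{1/5-\gamma}\big)^{5/2}.
\]
Thus \eqref{K3} holds if $CA^{2/5}\le A$. We now fix $A$.

{\bf Step 2: regularity of the datum.} Suppose that $M(x)>0$, and let $s,\lambda$ be as above. Lemma \ref{traj}(c) at $t=0$ gives $|x|\ge c_\gamma$. Part (b) then gives
\begin{equation}\label{lam}
\lambda\ge c_\gamma r_x^{2/3+C\delta}.
\end{equation}
This proves the first bound in \eqref{hol}.

For $x'\ne x$, put $d(t)=|X(t,x)-X(t,x')|$ and $g=\log(r/d)$, where $r$ is evaluated along $X(t,x)$. As long as $t\le s$ and $g\ge\log(1/c_1)$, Lemma \ref{vel}(ii) applies. Since $\Lambda\le{\rm Id}$ as a quadratic form, the leading terms $\Sigma$ in the bounds for $\dot r/r$ and $\dot d/d$ cancel, and
\[
\dot g\ge-C\delta|X|^{-\gamma}\big(1+(r/|X|)^{1/4}g\big).
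\]
By Gronwall's inequality and \eqref{ints},
\[
g(t)\ge\tfrac12g(0)-C\delta\log(2/\lambda).
\]
If the right side exceeds $\log(1/c_1)$, this bound persists up to time $s$. If it does not, then $\lambda^{-C\delta}(d(0)/r_x)^{1/2}\ge c$. Since $r(s)\le\lambda$, in both cases
\[
\min\big(1,d(s)/\lambda\big)\le C\lambda^{-C\delta}\big(d(0)/r_x\big)^{1/2}.
\]
Now $M(x')\ge\Theta_\ep(X(s,x'),s)$. The bounds on $\Theta_\ep$ and its gradient, with \eqref{lam}, yield
\[
M(x)-M(x')\le C\lambda^{-1-\gamma}\min\big(1,d(s)/\lambda\big)\le C_\gamma r_x^{-\beta}\big(|x-x'|/r_x\big)^{1/2}.
\]
The resulting inequality is trivial if $M(x)=0$.

When $|x-x'|\le\frac12\max(r_x,r_{x'})$, we apply it in both directions. Otherwise we use $Mr\le C_\gamma r^{1-\beta}$. As $1-\beta<1/2$, this proves the second bound in \eqref{hol}.

{\bf Step 3: the bound before $T$.} Let $t<T$. If $s\le t$, then $\lambda^\gamma\ge\gamma^2(T-t)/2$, and \eqref{bdd} follows from $M\le\gamma\lambda^{-1-\gamma}$. If $s\ge t$, Lemma \ref{traj}(c) and \eqref{K2} give $r\,\mathcal Tq\le\delta|X(t)|^{-\gamma}\le C_\gamma/(T-t)$.
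\end{proof}

\begin{theorem}\label{mean}
Let $0<\alpha<1/3$, $\kappa\in\{0,1\}$, and let $\gamma$ be small enough. Then \eqref{trans}, with $\kappa\mu$ in place of $\mu$, has a global solution as in Lemma \ref{weak} with $u(0)\in\mathcal X^\alpha$. On $[0,T)$ it is the classical solution, and $T_*=T$. For $t\in[T,2T]$ and $0<|x|^\gamma\le1/32$,
\begin{equation}\label{strain}
u_r\ge c|x|^{-\gamma}r,\qquad u_z(0,z)\le-cz^{1-\gamma}\quad(z>0).
\end{equation}
\end{theorem}

\begin{proof}
For fixed $\ep$, the velocities generated by $\mathcal K_\ep$ are uniformly log-Lipschitz. Their flows and inverse flows are therefore equicontinuous and depend continuously on $q$. So $\mathcal T$ is continuous and compact in the uniform norm. Schauder's theorem gives a fixed point $q^\ep$, which solves
\[
\p_tq^\ep+\dv(u^\ep q^\ep)=\kappa\chi_\ep f,\qquad u^\ep=\mathcal Bq^\ep .
\]

By \eqref{K3} and this equation, the $q^\ep$ are bounded in $L^\infty(I;L^{5/2})$ and weakly equicontinuous in time. Along a subsequence, $q^\ep(t)\rightharpoonup q(t)$ uniformly in $t$, and $u^\ep\to u$ uniformly by Lemma \ref{BS}. Hence $q$ solves the limit equation. We extend it beyond $2T$ by Lemma \ref{weak}(b).

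Take $\gamma$ so small that $1-\beta\ge\alpha$. By \eqref{hol} and the Schauder estimates, $u(0)\in\mathcal X^\alpha$. The bounds \eqref{strain} follow from Lemma \ref{vel}, because the points in question lie in $\mathcal A$ for small $\ep$.

On $[0,T]$ there is no force and the energy is conserved. By Lemma \ref{known}(b), $u$ is the classical solution on $[0,\min(T,T_*))$. The bound \eqref{bdd} and Lemma \ref{known}(a) give $T_*\ge T$. On the other hand, $q\ge\Theta/2$ for $z>0$ implies $\|\omega(t)\|_{L^\infty}\ge c_\gamma/(T-t)$. So $T_*=T$.
\end{proof}

\subsection{Convex integration with an energy current}

In this subsection we work in the half-plane $r>0$. Points are $y=(r,z)$, all differential operators are planar, and $\nabla^\perp=(-\p_z,\p_r)$. We regard $Q$ as a bounded open set in the variables $(y,t)$. We fix a continuous function $p$ on $Q$ with $rp\in L^1(Q)$.

A \emph{state} is a bounded continuous triple $U=(v,R,\varphi)$ on $Q$, where $v,\varphi$ are vectors and $R$ is a symmetric $2\times2$ matrix. Put
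\[
\mathcal F(U)=r\Big(v,\ \ v\otimes v+R,\ \ \big(\tfrac12|v|^2+\tfrac12\tr R+p\big)v+Rv+\varphi\Big).
\]
The map $\mathcal F$ is pointwise invertible, with a locally Lipschitz inverse.

A \emph{wave} is a triple $(W,V,J)\in C_c^\infty(Q)$, with $V$ symmetric, such that
\begin{equation}\label{wave}
\dv W=0,\qquad\p_tW+\dv V=0,\qquad\tfrac12\p_t\tr V+\dv J=0 .
\end{equation}
We write $U'\sim U$ if $\mathcal F(U')-\mathcal F(U)$ is a limit of waves in $L^1(Q)$. This relation is transitive, and it is preserved under bounded pointwise limits.

\begin{lemma}\label{step}
Let $U$ be a state and $a=\xi^\perp$ a unit vector. Let $\sigma>0$, $\tau$ and $\eta>0$ be continuous functions on $Q$ such that $b=\sigma+|\tau|/\sigma^2$ is bounded. Then there is a state $U'\sim U$ with
\begin{gather*}
|v'-v|\le Cb,\qquad|R'-R+\sigma^2a\otimes a|\le\eta,\\
|\varphi'-\varphi+\tfrac12\tau a|\le Cb\,|\xi\cdot Ra|+\eta .
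\end{gather*}
Moreover, $v'-v$ can be taken in any weak neighbourhood of $0$ in $L^2(Q)$.
\end{lemma}

\begin{proof}
{\bf Step 1: one wave.} Let $w(y,t,\vartheta)$ be continuous and periodic in $\vartheta$, with mean $\langle w\rangle=0$. Assume that it is compactly supported in a ball $B\Subset Q$ in the variables $(y,t)$. Put
\[
U^w=\Big(v+wa,\ \ R-\langle w^2\rangle a\otimes a,\ \ \varphi-\tfrac12\langle w^3\rangle a-w(\xi\cdot Ra)\xi\Big).
\]
With $\nu=v\cdot\xi$, direct expansion gives
\begin{equation}\label{diff}
\mathcal F(U^w)-\mathcal F(U)=r\Big(wa,\ \ \nu w(a\otimes\xi+\xi\otimes a)+g\,a\otimes a,\ \ \tfrac12\nu g\,\xi+ha\Big),
\end{equation}
where
\begin{align*}
g&=2w\,v\cdot a+w^2-\langle w^2\rangle,\\
h&=\big(\tfrac12g-\langle w^2\rangle\big)(v\cdot a+w)+\big(\tfrac12|v|^2+\tfrac12\tr R+p+a\cdot Ra\big)w-\tfrac12\langle w^3\rangle .
\end{align*}
Clearly $\langle g\rangle=0$. Also $\frac12\langle gw\rangle=\langle w^2\rangle v\cdot a+\frac12\langle w^3\rangle$, so $\langle h\rangle=0$.

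For any $\Phi_1,\Phi_2,\Phi_3\in C_c^\infty(B)$, the following triple is a wave:
\begin{gather*}
W=\nabla^\perp\Delta\Phi_1,\qquad J=-\tfrac12\p_t\nabla\Phi_2+\nabla^\perp\Phi_3,\\
V=-\p_t(\nabla\otimes\nabla^\perp+\nabla^\perp\otimes\nabla)\Phi_1+(\nabla^\perp\otimes\nabla^\perp)\Phi_2 .
\end{gather*}
Let $\nu_0$ be a constant. Mollify $rw$, $rg$, $rh$ slightly and take
\[
\Phi_1=k^{-3}\p_\vartheta^{-3}(rw),\qquad\Phi_2=k^{-2}\p_\vartheta^{-2}(rg),\qquad\Phi_3=k^{-1}\p_\vartheta^{-1}(rh),
\]
evaluated at $\vartheta=k(\xi\cdot y-\nu_0t)$. Here $\p_\vartheta^{-1}$ is the primitive with zero mean. For large $k$, this wave is uniformly as close as we wish to \eqref{diff} with $\nu_0$ in place of $\nu$. Moreover, $W\rightharpoonup0$ as $k\to\infty$.

Adding the wave to $\mathcal F(U)$ defines a new state. It equals $U^w$ up to an arbitrarily small error, and a further error of order $\sup_B|\nu-\nu_0|$ which affects only $R$ and $\varphi$. The constant in the latter depends only on local bounds for $U$, $w$, $p$ and $1/r$.

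{\bf Step 2: covering.} Cover $Q$ by a locally finite family of small balls $B_j\Subset Q$, whose overlap is bounded by an absolute constant. Choose $\psi_j\in C_c(B_j)$ with $\psi_j\ge0$ and $\sum\psi_j^2=1$. Then $N=\sum\psi_j^3\in[c,1]$. The roots of
\[
w^2-\frac{\tau}{N\sigma^2}\,w-\sigma^2=0
\]
have opposite signs and are bounded by $Cb$. A periodic step function with these two values and zero mean has $\langle w^2\rangle=\sigma^2$ and $\langle w^3\rangle=\tau/N$. Mollify it in $\vartheta$ and multiply it by $\psi_j$ to obtain $w_j$. Then $\sum\langle w_j^2\rangle$ and $\sum\langle w_j^3\rangle$ equal $\sigma^2$ and $\tau$, up to arbitrarily small errors.

Apply Step 1 successively to $w_1,w_2,\dots$, with $\nu_0$ equal to the original value of $v\cdot\xi$ at the centre of $B_j$. The passage from $U$ to $U^w$ changes neither $v\cdot\xi$ nor $\xi\cdot Ra$. Hence the error $\sup_{B_j}|\nu-\nu_0|$ is, up to an arbitrarily small amount, at most the oscillation on $B_j$ of the original $v\cdot\xi$. By the bounded overlap, all intermediate states obey bounds that do not depend on the radii of the balls. We may therefore choose first the radii, and then the mollifications and frequencies, so that the accumulated errors at each point are below any prescribed positive continuous function. This gives the stated bounds. The relation $U'\sim U$ follows by dominated convergence, and the weak smallness by taking the frequencies large.
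\end{proof}

\begin{proposition}\label{CIprop}
Let $U_0=(u,\mu\,{\rm Id},\varphi_0)$ be a state such that $|\varphi_0|/\mu$ is bounded. Then there are states $(v^j,0,0)\sim U_0$ with
\[
|v^j-u|\le C\big(\sqrt\mu+|\varphi_0|/\mu\big),\qquad v^j\rightharpoonup u\ \text{ in }L^2(Q).
\]
\end{proposition}

\begin{proof}
Let $a_1,a_2,a_3$ be unit vectors at mutual angles $2\pi/3$. The matrices $a_i\otimes a_i$ form a basis of the symmetric matrices, and their sum is $\frac32{\rm Id}$. So there is $c_2>0$ such that $|R-{\rm Id}|\le c_2$ implies $R-\frac12{\rm Id}=\sum\sigma_i^2a_i\otimes a_i$ with $\sigma_i^2\in[\frac14,\frac12]$.

Put $\mu_n=4^{-n}\mu$. Suppose that $U_n\sim U_0$ satisfies $|R_n-\mu_n{\rm Id}|\le c_2\mu_n$, and that $b_n=\sqrt{\mu_n}+|\varphi_n|/\mu_n$ is bounded. Decompose $R_n-\frac12\mu_n{\rm Id}$ as above. Apply Lemma \ref{step} in the directions $a_1,a_2,a_3$, with $\tau=0$ and a small function $\eta$. The resulting state satisfies
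\[
|v'-v_n|\le C\sqrt{\mu_n},\qquad|R'-\tfrac12\mu_n{\rm Id}|\le3\eta,\qquad|\varphi'|\le C\mu_nb_n .
\]
Next apply the lemma with $a=e_r$ and then with $a=e_z$, taking $\sigma^2=\mu_n/4$ and $\tau=2\varphi'\cdot a$. In these two steps $b\le Cb_n$ and $|\xi\cdot Ra|\le4\eta$. We obtain $U_{n+1}\sim U_n$ with
\[
|v_{n+1}-v_n|\le Cb_n,\qquad|R_{n+1}-\mu_{n+1}{\rm Id}|\le5\eta,\qquad|\varphi_{n+1}|\le C(1+b_n)\eta .
\]
Choose $\eta$ so that $5\eta\le c_2\mu_{n+1}$ and $|\varphi_{n+1}|\le\mu_{n+1}^{3/2}$. Then the induction continues, with $b_n\le2^{1-n}\sqrt\mu$ for $n\ge1$.

Thus $U_n$ converges uniformly to a state $(v,0,0)\sim U_0$ with $|v-u|\le Cb_0$. By making the increments weakly small in a summable way, we can place $v$ in any weak neighbourhood of $u$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
Take $u$ from Theorem \ref{mean} with $\kappa=1$, let $p$ be its pressure in \eqref{mom}, and set $u_0=u(0)$. Then (i) holds, and (iv) follows from Lemma \ref{weak}(b).

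Put $E(t)=\frac12\|u(t)\|_{L^2}^2+\int\mu\,dx$ and
\[
\mathcal D_0=\mu\frac{u_r}r-\p_t\mu-\dv\Big(\mu\frac{\dot L}Lx\Big).
\]
By \eqref{strain} and \eqref{muev},
\[
\mathcal D_0\ge(c-5\gamma)L^{-\gamma}\mu>0\quad\text{on }Q,
\]
and $\mathcal D_0=0$ almost everywhere outside $Q$. By \eqref{en}, $E'=-\int\mathcal D_0\,dx$. So $E$ has the stated properties.

For (ii), take $\varphi_0=\mu(\dot Lx/L-u)$. Then $|\varphi_0|/\mu$ is bounded, and \eqref{en} becomes
\begin{equation}\label{suben}
\p_t\Big(\frac{|u|^2}2+\mu\Big)+\dv\Big[\Big(\frac{|u|^2}2+\mu+p\Big)u+\mu u+\varphi_0\Big]=-\mathcal D_0 .
\end{equation}
Let $v$ be one of the fields of Proposition \ref{CIprop} on $Q$, and put $v=u$ elsewhere.

The three-dimensional divergence of an axisymmetric vector or tensor $G$ without $\theta$-components equals $r^{-1}\dv_{r,z}(rG)$. So a wave divided by $r$ solves \eqref{wave} in $\R^3\times\R$, and the same is true of $L^1$ limits of waves. Add these equations to $\dv u=0$, \eqref{mom} and \eqref{suben}. We find that $(v,p)$ solves \eqref{euler} and that
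\[
\mathcal D[v]=\mathcal D_0\ge0 .
\]
The difference $v-u$ is bounded, has bounded support, and is continuous off $\p Q$. Every time slice of $\p Q$ is a null set, so $v\in C([0,\infty);L^2)$. Each wave satisfies $\int\tr V\,dy=0$ at all times. Hence $\frac12\|v(t)\|_{L^2}^2=E(t)$ for almost every $t$, and by continuity for every $t$.

For (iii), take $\varphi_0=0$. The same argument gives a weak solution with energy $E$. Now $|v-u|\le C\sqrt\mu$, so $v$ is also continuous across $\p Q$.

All these solutions equal the classical one for $t<T$, and hence agree at $t=T$ by continuity. Finally, $v^j\rightharpoonup u$, whereas
\[
\|v^j(t)\|_{L^2}^2-\|u(t)\|_{L^2}^2=2\int\mu\,dx>0\qquad(T<t<2T).
\]
So the sequence $v^j$ has infinitely many distinct restrictions to every interval $(T,T+\tau)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
Take $u$ from Theorem \ref{mean} with $\kappa=0$. It conserves energy by \eqref{en}, and (i) is contained in \eqref{strain}.

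For (ii), we first show that $q^\ep(t)\to q(t)$ strongly in $L^2$. At $t=0$ this follows from \eqref{hol} and dominated convergence. Since $u\in L^\infty_tH^1$ and $q\in L^\infty_tL^2$, the norm $\|q(t)\|_{L^2}$ is constant by the theory of DiPerna and Lions \cite{DL}. The norms $\|q^\ep(t)\|_{L^2}$ are constant as well. So the weak convergence is strong for every $t\in I$.

Let $\lambda$ be small and $\ep<\lambda/2$. Consider the particles that lie in
\[
\{\lambda\le|x|\le2\lambda,\ \ 1/2\le z/r\le2\}
\]
at time $T$. They are marked at that time, occupy a volume $c\lambda^3$, and carry $q^\ep\ge m_\lambda:=c_\gamma\lambda^{-1-\gamma}$. By Lemma \ref{traj}, at time $t\in(T,2T]$ they lie in $\Omega_t=\{r^\gamma\ge c\gamma(t-T)\}$. Letting $\ep\to0$, we get
\[
\int_{\Omega_t}\min(|q(t)|,m_\lambda)^3\,dx\ge c_\gamma\lambda^{-3\gamma}.
\]
The right side tends to infinity as $\lambda\to0$. Since $r$ is bounded below on $\Omega_t$, we conclude that $\omega(t)\notin L^3(\Omega_t)$.
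\end{proof}

\end{document}
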